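\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,margin=3cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Prime solutions of polynomial equations]{Prime solutions of polynomial equations in $O(d2^d)$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hardy--Littlewood formula for the number of prime solutions of a polynomial equation of degree $d$ whose leading form has Birch rank at least $4(d-1)2^d+3$. For a generic leading form, $d2^d+2$ variables suffice.

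Birch's theorem on integer solutions requires rank greater than $(d-1)2^d$, whereas the theorems of Yamagishi and of Liu and Zhao on prime solutions require rank of order $d^24^d$. Our results close this gap up to a factor of about four in general, and asymptotically for generic forms.

The main ingredient is a sharp mean value estimate for exponential sums with an arbitrary weight on each variable. We obtain it by applying the Cotlar--Stein lemma to a family of operators indexed by the circle. Their almost orthogonality follows from a version of Weyl's inequality in which the differences are restricted to coordinate subspaces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $F\in\Z[x_1,\ldots,x_n]$ have degree $d\ge2$, and let $F_0$ be its homogeneous part of degree $d$. The \emph{Birch rank} of $F$ is
$$
\rk(F)\coloneqq n-\dim\{x\in\C^n:\nabla F_0(x)=0\},
$$
so a nonsingular form has rank $n$. A fundamental theorem of Birch~\cite{Birch} gives an asymptotic formula for the number of integer solutions of $F(x)=m$ in a large box, provided that
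\begin{equation}\label{e:birch}
\rk(F)>(d-1)2^d.
\end{equation}

A solution is called \emph{prime} if all its coordinates are prime numbers. Cook and Magyar~\cite{CM} extended Birch's theorem to prime solutions, under a much stronger hypothesis on the rank. Later work~\cite{Y1,Y2,LZ} lowered the required rank to $O(d^24^d)$, which is about the square of the threshold in~\eqref{e:birch}. This leaves the problem of whether prime solutions can be counted with a number of variables of the same order as in Birch's theorem. We show that they can.

\subsection{Main results}

We begin with the consequence for nonsingular forms, which is a local--global principle.

\begin{corollary}[Nonsingular forms]\label{c:main}
Let $F\in\Z[x_1,\ldots,x_n]$ be a nonsingular form of degree $d\ge2$, where
$$
n\ge4(d-1)2^d+3.
$$
\begin{enumerate}
\item Suppose that $F$ has a zero in $(0,\infty)^n$ and a zero in $(\Z_p^\times)^n$ for every prime $p$. Then the prime zeros of $F$ are Zariski dense in the hypersurface $F=0$.
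\item Suppose that $F$ takes a positive value on $(0,\infty)^n$. Then $F(x)=m$ has a prime solution for every sufficiently large integer $m$ that lies in $F((\Z_p^\times)^n)$ for all $p$.
\end{enumerate}
\end{corollary}

To state the underlying asymptotic formula, let $\vartheta(x)=\log x$ if $x$ is prime and $\vartheta(x)=0$ otherwise. Fix a box $\mathcal R=\prod_{j=1}^n(a_j,b_j]\subseteq(0,1]^n$, and set
$$
R_F(m;P)\coloneqq\sum_{\substack{x\in P\mathcal R\cap\Z^n\\F(x)=m}}\vartheta(x_1)\cdots\vartheta(x_n).
$$
The singular series is $\mathfrak S(m)\coloneqq\prod_p\sigma_p(m)$, where
$$
\sigma_p(m)\coloneqq\lim_{k\to\infty}\frac{p^k}{\phi(p^k)^n}\,\#\bigl\{b\in((\Z/p^k\Z)^\times)^n:F(b)\equiv m\bmod p^k\bigr\}.
$$
The singular integral $\mathfrak J$ is the continuous density of the image under $F_0$ of Lebesgue measure on $\mathcal R$. Their existence and positivity are treated in Lemma~\ref{l:local}.

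\begin{theorem}[Arbitrary polynomials]\label{t:main}
Let $F\in\Z[x_1,\ldots,x_n]$ have degree $d\ge2$, and suppose that
\begin{equation}\label{e:rank}
\rk(F)\ge4(d-1)2^d+3.
\end{equation}
Then, for every $A>0$ and all integers $m$ and $P\ge3$,
\begin{equation}\label{e:HL}
R_F(m;P)=\mathfrak S(m)\mathfrak J(m/P^d)P^{n-d}+O_{F,\mathcal R,A}\bigl(P^{n-d}(\log P)^{-A}\bigr).
\end{equation}
\end{theorem}

For generic forms, the factor $4$ can be replaced by $d/(d-1)$.

\begin{theorem}[Generic polynomials]\label{t:generic}
Let $d\ge2$ and $n\ge d2^d+2$. In the space of forms of degree $d$ in $n$ variables, there is a nonempty Zariski open set $U$ such that~\eqref{e:HL} holds for every $F\in\Z[x_1,\ldots,x_n]$ of degree $d$ with $F_0\in U$.
\end{theorem}

Theorem~\ref{t:main} rests on an estimate that has nothing to do with primes. For $f\colon\{1,\ldots,P\}\to\C$, write
$$
\|f\|_2\coloneqq\Bigl(\frac1P\sum_{x=1}^P|f(x)|^2\Bigr)^{1/2},\qquad
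\|f\|_{u^{d+1}}\coloneqq\sup_{\substack{g\in\R[x]\\\deg g\le d}}\Bigl|\frac1P\sum_{x=1}^Pf(x)e(g(x))\Bigr|,
$$
where $e(t)=e^{2\pi it}$. Given such functions $f_1,\ldots,f_n$, define
\begin{equation}\label{e:S}
S(\alpha)\coloneqq\sum_{1\le x_1,\ldots,x_n\le P}f_1(x_1)\cdots f_n(x_n)e(\alpha F(x)).
\end{equation}

\begin{theorem}[Mean value estimate with arbitrary weights]\label{t:mean}
Let $F\in\Z[x_1,\ldots,x_n]$ have degree $d\ge2$ and satisfy~\eqref{e:rank}. There exists $c=c(d)>0$ such that, for all $f_1,\ldots,f_n$ and every $1\le i\le n$,
$$
\int_0^1|S(\alpha)|\,\mathrm d\alpha\ll_FP^{n-d}\,\|f_i\|_{u^{d+1}}^{c}\|f_i\|_2^{1-c}\prod_{j\ne i}\|f_j\|_2.
$$
\end{theorem}

The factor $P^{n-d}$ is optimal, as one sees by taking every $f_j$ equal to $1$. By orthogonality, the same bound holds for the weighted number of solutions of $F(x)=m$. Theorem~\ref{t:mean} is thus a generalized von Neumann estimate for this equation: the weighted count is small as soon as one weight is uncorrelated with polynomial phases.

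We do not reach the threshold~\eqref{e:birch} itself, and we treat only a single equation. The implied constant in~\eqref{e:HL} is ineffective, because the proof uses the Siegel--Walfisz theorem.

\subsection{Previous work}

\subsubsection{Prime solutions}

Diagonal equations in primes are the subject of the Waring--Goldbach problem; see Hua~\cite{Hua}. For quadratic forms, Liu~\cite{Liu} treated generic forms in ten variables, Zhao~\cite{Zhao} treated nonsingular forms in nine variables, and Green~\cite{Green} treated generic forms in eight variables. We do not improve on these results, and the interest of our theorems lies in the case $d\ge3$.

In general degree, the method of Cook and Magyar~\cite{CM} uses a regularity lemma for polynomials and gives a threshold of tower type. Yamagishi~\cite{Y1} obtained the first exponential threshold, of size $O(d^54^d)$. The smallest thresholds that we know of in the literature are
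$$
n\ge d^24^{d+2}
$$
for nonsingular forms, due to Liu and Zhao~\cite{LZ}, and a threshold of the same order for the Birch rank, due to Yamagishi~\cite{Y2}. The papers~\cite{CM,LZ} also cover systems of equations.

\subsubsection{Integer solutions}

For nonsingular forms of large degree, Browning and Prendiville~\cite{BP} weakened~\eqref{e:birch} to $n\ge(d-\frac12\sqrt d)2^d$. More is known in small degrees. As $d\to\infty$, the number of variables in Theorem~\ref{t:main} is therefore $4+o(1)$ times the number in these results for integers, and the number in Theorem~\ref{t:generic} is $1+o(1)$ times it. The following table lists the least admissible $n$ for nonsingular forms.
\begin{center}
\begin{tabular}{l|rrrr}
&$d=3$&$d=4$&$d=5$&$d=10$\\\hline
Integers, Birch~\cite{Birch}&$17$&$49$&$129$&$9217$\\
Primes, Liu--Zhao~\cite{LZ}&$9216$&$65536$&$409600$&$1677721600$\\
Primes, Theorem~\ref{t:main}&$67$&$195$&$515$&$36867$\\
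Primes, Theorem~\ref{t:generic} (generic)&$26$&$66$&$162$&$10242$
\end{tabular}
\end{center}

\subsection{An overview of the proofs}

We use the circle method with major arcs of polylogarithmic height. These are handled by the Siegel--Walfisz theorem, so the task is to bound the integral of $|S(\alpha)|$ over the minor arcs. In Birch's argument, each application of the Cauchy--Schwarz inequality halves the exponent of the saving and so doubles the number of variables needed. We must therefore remove the weights $f_j$ with almost no applications beyond the $d-1$ that Birch already makes.

\subsubsection{Generic forms}

Partition the variables into $d$ blocks of nearly equal size. In the $j$th differencing step, we shift every variable except those in the $j$th block. This lowers the degree as usual, and it also removes the weights on that block. The last block is held fixed in the final linear sum. For generic quadratic forms, removing the weights in this way goes back to Liu~\cite{Liu}.

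The saving is governed by the rank of the multilinear form of $F_0$ when its $j$th argument is required to vanish on the $j$th block. For generic $F_0$ this rank is $n-\lceil n/d\rceil$, which gives Theorem~\ref{t:generic}.

\subsubsection{Arbitrary forms}

For a diagonal form the rank just described is zero. In that case no pointwise bound can hold for arbitrary weights, since the weights may cancel the phase. Like Liu and Zhao~\cite{LZ}, we turn to a mean value estimate, so that only a small saving is needed from the primes themselves.

Split the variables as $x=(y,z)$, and let $M_\alpha$ be the averaging operator with kernel $e(\alpha F(y,z))$. Then $P^{-n}S(\alpha)$ is a matrix coefficient of $M_\alpha$, and the weights appear only as test vectors. By the Cotlar--Stein lemma, it is enough to show that $M_\alpha^*M_\beta$ and $M_\alpha M_\beta^*$ are small when $\alpha-\beta$ lies on the minor arcs. Passing from weighted sums at two frequencies to an unweighted sum at their difference is familiar from Bourgain's restriction estimate for the squares~\cite{Bourgain}. The difference of two frequencies also underlies the repulsion principle of Rydin Myerson~\cite{RM}.

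The kernel of $M_\alpha^*M_\beta$ is
$$
\E_y\,e\bigl(\beta F(y,z)-\alpha F(y,z')\bigr).
$$
Differencing only in $y$ would see just the form $F_0(y,0)$, which may vanish identically. We instead write $z'=z+s$ and fix $s$. As a polynomial in $(y,z)$, the phase then has leading form $(\beta-\alpha)F_0(y,z)$. The Hilbert--Schmidt norm supplies a first difference in $y$, and all later differences may be taken in both $y$ and $z$. The relevant rank is now that of the multilinear form of $F_0$ with just one argument restricted. This is a subadditive function of the set of variables $y$, so we can split the variables to give each of $y$ and $z$ about half of the total rank.

This splitting costs a factor $2$, and the square root in the Cotlar--Stein lemma costs another. Finally, we keep one variable, with its weight, inside the kernel of $M_\alpha$. This makes each operator small and gives the extra saving in Theorem~\ref{t:mean}.

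\subsection{Organization of the paper}

Section~\ref{s:prelim} collects notation and the facts that we need about rational approximation, sums over primes, rank and almost orthogonality. Section~\ref{s:weyl} contains the Weyl inequality with restricted differences, and Section~\ref{s:mean} contains the proof of Theorem~\ref{t:mean}. In Section~\ref{s:primes} we evaluate the major arcs and deduce the results on prime solutions.

\section{Notation and preliminaries}\label{s:prelim}

Throughout, $F\in\Z[x_1,\ldots,x_n]$ has degree $d\ge2$ and leading form $F_0$. Implied constants may depend on $F$ and $\mathcal R$. The scale $P$ is a positive integer, $[P]\coloneqq\{1,\ldots,P\}$, and $L\coloneqq\log P$. Functions on $[P]$ are extended by zero to $\Z$, and $\E$ denotes an average over a finite set. We write $\T=\R/\Z$. For a real vector $\xi$, its Euclidean length is $|\xi|$, and $\|\xi\|$ is its distance to the integer lattice in the maximum norm.

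For $I\subseteq[n]$, we regard $\Z^I$ and $\C^I$ as the sets of vectors in $\Z^n$ and $\C^n$ that vanish outside $I$. We write $I^c=[n]\setminus I$ and $x=x_I+x_{I^c}$, and $\mathbf e_1,\ldots,\mathbf e_n$ is the standard basis. We fix a smooth function $\omega\colon\R\to[0,1]$ that equals $1$ on $[0,1]$ and is supported on $[-1,2]$. For a vector $t$ of any length, $\omega(t)$ means $\prod_j\omega(t_j)$.

\subsection{Rational approximation}

Define the \emph{height} of $\theta\in\T$ at scale $P$ by
$$
\cQ(\theta)\coloneqq\min_{q\in\mathbb N}\max\{q,P^d\|q\theta\|\}.
$$
Dirichlet's theorem gives $1\le\cQ(\theta)\le P^{d/2}$. For each $q$, the set where $P^d\|q\theta\|\le Q$ has measure at most $2QP^{-d}$. Hence $\{\cQ\le Q\}$ has measure at most $2Q^2P^{-d}$, and a dyadic decomposition gives
\begin{equation}\label{e:height}
\int_{\{\cQ\ge Q\}}\cQ(\theta)^{-s}\,\mathrm d\theta\ll_sQ^{2-s}P^{-d}\qquad(s>2,\ Q\ge1).
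\end{equation}
Directly from the definition, $\cQ(\theta)\le|a|\cQ(a\theta)$ for every nonzero integer $a$.

\subsection{Exponential sums over primes}

We use Hua's estimate~\cite[Theorem~10]{Hua} in the following form. For every $A>0$ there is $\sigma=\sigma(A,d)>0$ such that
\begin{equation}\label{e:hua}
\sum_{p\le t}e(g(p))\ll_{A,d}t(\log t)^{-A-1}
\end{equation}
whenever $g\in\R[x]$ has degree $d$ and its leading coefficient is a reduced fraction $a/q$ with $(\log t)^\sigma<q\le t^d(\log t)^{-\sigma}$. The bound is uniform in the other coefficients.

\begin{lemma}[Weyl sums over primes]\label{l:hua}
For every $A>0$ there is $B=B(A,d)$ with the following property. Let $P$ be large, and let $g\in\R[x]$ have degree $d$ and leading coefficient $\theta$, where $\cQ(\theta)>L^B$. Then, for every interval $J\subseteq[P]$,
$$
\sum_{x\in J}\vartheta(x)e(g(x))\ll_{A,d}PL^{-A}.
$$
\end{lemma}

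\begin{proof}
Take $B=\sigma+d(A+1)$. By Dirichlet's theorem there is a reduced fraction $a/q$ with $q\le P^dL^{-B}$ and $|q\theta-a|\le L^BP^{-d}$. The hypothesis forces $q>L^B$, and so $|\theta-a/q|\le P^{-d}$.

Put $g_1(x)=g(x)-(\theta-a/q)x^d$. We apply~\eqref{e:hua} for $PL^{-A-1}\le t\le P$ and the trivial bound for smaller $t$. This gives $\sum_{p\le t}e(g_1(p))\ll_{A,d}PL^{-A-1}$ for all $t\le P$. The function $(\log x)e((\theta-a/q)x^d)$ has supremum and total variation $O(L)$ on $[1,P]$, so partial summation completes the proof.
\end{proof}

\subsection{Geometric rank}

The directional derivatives of $F_0$ define a symmetric multilinear form with integer coefficients,
$$
T(h_1,\ldots,h_d)\coloneqq\partial_{h_1}\cdots\partial_{h_d}F_0.
$$
Let $I_1,\ldots,I_d\subseteq[n]$. For $k\in[d]$ and $h=(h_j)_{j\ne k}\in\prod_{j\ne k}\C^{I_j}$, put
$$
T_k(h)\coloneqq\bigl(T(h_1,\ldots,h_{k-1},\mathbf e_i,h_{k+1},\ldots,h_d)\bigr)_{i\in I_k},
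$$
and let $X_k\subseteq\prod_{j\ne k}\C^{I_j}$ be the variety on which $T_k$ vanishes.

The codimension of $X_k$ does not depend on $k$. To see this, fix $k\ne l$. Let $S_r$ be the set of $(h_j)_{j\ne k,l}$ for which the resulting bilinear form on $\C^{I_k}\times\C^{I_l}$ has rank $r$. The fibres of both $X_k$ and $X_l$ over $S_r$ are linear subspaces of codimension $r$. Both varieties therefore have codimension $\min_r(r+\codim S_r)$, the minimum being over nonempty strata. We may thus define
$$
\rho(I_1,\ldots,I_d)\coloneqq\codim X_k,\qquad\rho(I)\coloneqq\rho(I,[n],\ldots,[n]).
$$
This is the \emph{geometric rank} of the restricted form. The notion and its symmetry are due to Kopparty, Moshkovitz and Zuiddam~\cite{KMZ}. The rank is positive unless the restricted form vanishes identically.

\begin{lemma}[Splitting the rank]\label{l:split}
We have $\rho([n])\ge\rk(F)$. If $K$ is a positive integer and $\rk(F)\ge2K+1$, then for every $i\in[n]$ there is a partition $[n]=\{i\}\sqcup Y\sqcup Z$ with $\rho(Y)\ge K$ and $\rho(Z)\ge K$.
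\end{lemma}

\begin{proof}
Every irreducible component of a closed affine cone contains the origin. The affine dimension theorem therefore gives
\begin{equation}\label{e:cones}
\codim(X\cap X')\le\codim X+\codim X'
\end{equation}
for any two such cones in the same space. Now $\rho(I)$ is the codimension of the cone
$$
X(I)\coloneqq\{(h_2,\ldots,h_d)\in(\C^n)^{d-1}:T(\mathbf e_j,h_2,\ldots,h_d)=0\text{ for all }j\in I\}.
$$
We have $T(\mathbf e_j,x,\ldots,x)=(d-1)!\,\partial_jF_0(x)$. Hence the intersection of $X([n])$ with the $n$-dimensional diagonal has dimension $n-\rk(F)$. By~\eqref{e:cones} this dimension is at least $n-\rho([n])$, which proves the first assertion.

Since $X(I\cup J)=X(I)\cap X(J)$, the function $\rho$ is monotone, and by~\eqref{e:cones} it is subadditive. Also $\rho(\varnothing)=0$ and $\rho(\{j\})\le1$ for every $j$. It follows that $\rho([n]\setminus\{i\})\ge2K$. Add the elements of $[n]\setminus\{i\}$ one at a time to the empty set. Each addition raises $\rho$ by at most $1$, so we reach a set $Y$ with $\rho(Y)=K$. By subadditivity, the set $Z$ of remaining elements has $\rho(Z)\ge K$.
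\end{proof}

\begin{lemma}[Rank of a generic form]\label{l:generic}
Fix nonempty sets $I_1,\ldots,I_d\subseteq[n]$. Then $\rho(I_1,\ldots,I_d)\ge\min_j|I_j|$ for all $F_0$ in a nonempty Zariski open subset of the space $\mathcal F$ of complex forms of degree $d$.
\end{lemma}

\begin{proof}
Let $\mathcal H=\prod_{j<d}(\C^{I_j}\setminus\{0\})$, and fix $h\in\mathcal H$. Differential operators with constant coefficients form an integral domain. The operators $\partial_{h_1}\cdots\partial_{h_{d-1}}\partial_i$ with $i\in I_d$ are therefore linearly independent, and so they are independent as linear functionals on $\mathcal F$. Thus the condition $T_d(h)=0$ defines a subspace of codimension $|I_d|$ in $\mathcal F$.

It follows that the set of pairs $(F_0,h)\in\mathcal F\times\mathcal H$ with $T_d(h)=0$ has dimension $\dim\mathcal F+\dim\mathcal H-|I_d|$. By the fibre dimension theorem, $X_d\cap\mathcal H$ is empty or has codimension at least $|I_d|$ for all $F_0$ in a nonempty open set. The rest of $X_d$ lies in the subspaces $\{h_j=0\}$, which have codimensions $|I_j|$.
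\end{proof}

\subsection{Almost orthogonality}

We need the continuous form of the Cotlar--Stein lemma (see~\cite[Chapter~VII]{Stein}), and we recall its proof.

\begin{lemma}[Cotlar--Stein]\label{l:cotlar}
Let $E\subseteq\T$ be measurable, and let $(M_\alpha)_{\alpha\in E}$ be a bounded measurable family of operators between two finite-dimensional Hilbert spaces. Suppose that $\psi\in L^1(\T)$ is nonnegative and that
$$
\max\{\|M_\alpha^*M_\beta\|,\|M_\alpha M_\beta^*\|\}\le\psi(\alpha-\beta)^2\qquad(\alpha,\beta\in E).
$$
Then the operator $M=\int_EM_\alpha\,\mathrm d\alpha$ has norm at most $\int_\T\psi$.
\end{lemma}

\begin{proof}
Put $C=\sup_\alpha\|M_\alpha\|$, and consider a product $M_{\alpha_1}^*M_{\alpha_2}\cdots M_{\alpha_{2k-1}}^*M_{\alpha_{2k}}$. We may bound its norm by grouping the factors in consecutive pairs, starting with either the first factor or the second. The geometric mean of the two bounds is at most $C\prod_{j<2k}\psi(\alpha_j-\alpha_{j+1})$. Integration over $E^{2k}$ gives
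$$
\|M\|^{2k}=\|(M^*M)^k\|\le C\Bigl(\int_\T\psi\Bigr)^{2k-1}.
$$
Now take $2k$th roots and let $k\to\infty$.
\end{proof}

\section{Weyl estimates with restricted differences}\label{s:weyl}

In this section we adapt the differencing argument of Davenport~\cite{Davenport} and Birch~\cite{Birch} to differences in prescribed coordinate subspaces. The multilinear form that arises is no longer symmetric, so we first prove a shrinking lemma that does not need symmetry.

\subsection{A shrinking lemma}

For $A\ge1$ and $u\in\Z^r$, let $\gamma_A(u)\coloneqq A^{-r}\exp(-\pi|u|^2/A^2)$. These weights have total mass $O_r(1)$. Poisson summation gives
\begin{equation}\label{e:poisson}
\sum_{v\in\Z^r}\gamma_B(v)e(v\cdot\xi)=G_B(\xi)\coloneqq\sum_{k\in\Z^r}\exp(-\pi B^2|\xi-k|^2).
\end{equation}
Splitting the exponent into two equal parts, we see that
\begin{equation}\label{e:G}
0<G_B(\xi)\ll_r\exp\bigl(-\tfrac\pi2B^2\|\xi\|^2\bigr)\qquad(B\ge1).
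\end{equation}
The next lemma is a variant of Schindler's extension~\cite{Schindler} of Davenport's shrinking lemma to nonsymmetric systems of linear forms.

\begin{lemma}[Shrinking]\label{l:shrink}
Let $W$ be a real $r_2\times r_1$ matrix, and set
$$
b(A,B)\coloneqq\sum_{u\in\Z^{r_1}}\sum_{v\in\Z^{r_2}}\gamma_A(u)\gamma_B(v)e(v\cdot Wu).
$$
If $1\le H\le\min\{A,B\}$, then
$$
0<b(A,B)\ll_{r_1,r_2}b(H,AB/H)+b(AB/H,H).
$$
\end{lemma}

\begin{proof}
Put $C=AB$ and consider the lattice
$$
\Gamma\coloneqq\{(u,C(Wu-k)):u\in\Z^{r_1},\ k\in\Z^{r_2}\}.
$$
By~\eqref{e:poisson}, for $1\le t\le C$ we have
$$
b(t,C/t)=t^{-r_1}\sum_{\lambda\in\Gamma}\exp(-\pi|\lambda|^2/t^2).
$$
Let $\lambda_1,\ldots,\lambda_{r_1+r_2}$ be the successive minima of $\Gamma$. The number of points of $\Gamma$ of length at most $t$ is comparable to $\prod_j\max\{1,t/\lambda_j\}$, with constants depending only on the dimension~\cite[Chapter~12]{Davenport}. Doubling $t$ multiplies this product by at most $2^{r_1+r_2}$. Summing over dyadic shells, we obtain
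$$
b(t,C/t)\asymp_{r_1,r_2}t^{-r_1}\prod_j\max\{1,t/\lambda_j\}.
$$
The logarithm of the right-hand side is a convex function of $\log t$. Its maximum over $[H,C/H]$ is therefore attained at an endpoint, and this interval contains $A$.
\end{proof}

\subsection{A weighted Weyl inequality}

\begin{proposition}[Weyl inequality with restricted differences]\label{p:weyl}
Let $I_1,\ldots,I_d\subseteq[n]$ be nonempty, and put $\rho=\rho(I_1,\ldots,I_d)$. Let $w\in C_c^\infty(\R^n)$ and $\varepsilon>0$. For $2\le j\le d$, let $b_j\colon\Z^n\to\C$ satisfy $|b_j|\le1$ and be independent of the coordinates in $I_j$. Let $\theta\in\R$, and let $\Phi$ be a real polynomial such that $\Phi-\theta F_0$ has degree less than $d$. Then
$$
\mathcal E\coloneqq P^{-|I_1^c|}\sum_{x_{I_1^c}}\Bigl|P^{-|I_1|}\sum_{x_{I_1}}w(x/P)b_2(x)\cdots b_d(x)e(\Phi(x))\Bigr|^2
$$
satisfies
$$
\mathcal E\ll_{F_0,w,\varepsilon}\cQ(\theta)^{-\frac{\rho}{(d-1)2^{d-2}}+\varepsilon}.
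$$
\end{proposition}

It is important that the bound is uniform in the lower order terms of $\Phi$.

\begin{proof}
\emph{Differencing.}\par
Write $\Delta_hf(x)=f(x+h)\overline{f(x)}$. For $1\le j\le d-1$ and $h_l\in\Z^{I_l}$, define
$$
\Sigma_j(h_1,\ldots,h_j)\coloneqq P^{-n}\sum_{x\in\Z^n}\Delta_{h_1}\cdots\Delta_{h_j}\bigl(w(\cdot/P)\,b_{j+1}\cdots b_d\,e(\Phi)\bigr)(x).
$$
This vanishes unless every $|h_l|$ is $O(P)$. Expanding the square in $\mathcal E$ gives
$$
\mathcal E=P^{-|I_1|}\sum_{h_1}\Sigma_1(h_1).
$$
If $j\le d-2$, the factor in $\Sigma_j$ that comes from $b_{j+1}$ is bounded by $1$ and depends only on the coordinates outside $I_{j+1}$. Applying Cauchy--Schwarz in those coordinates removes it and gives
$$
|\Sigma_j(h_1,\ldots,h_j)|^2\ll P^{-|I_{j+1}|}\sum_{h_{j+1}}|\Sigma_{j+1}(h_1,\ldots,h_{j+1})|.
$$
Put $r=|I_1|+\cdots+|I_{d-1}|$ and $h=(h_1,\ldots,h_{d-1})$. Using also Cauchy--Schwarz in the variables $h_l$ at each step, we obtain
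\begin{equation}\label{e:differenced}
\mathcal E^{2^{d-2}}\ll P^{-r}\sum_{|h|\ll P}|\Sigma_{d-1}(h)|.
\end{equation}

The phase in $\Sigma_{d-1}(h)$ is $\theta T(h_1,\ldots,h_{d-1},x)$ plus a term independent of $x$. The smooth weight is a product of $2^{d-1}$ translates of $w$ and $\overline w$, evaluated at $x/P$. This product is supported in the support of $w$, and its derivatives are bounded uniformly in $h$. The remaining factor does not depend on the coordinates in $I_d$. Summing by parts $n+1$ times in a suitable one of those coordinates gives
\begin{equation}\label{e:linear}
\Sigma_{d-1}(h)\ll\bigl(1+P\|\theta T_d(h)\|\bigr)^{-n-1}.
\end{equation}

\emph{Passing to Gaussian weights.}\par
Partition $\T^{I_d}$ into cubes of side $1/P$, and fix $h_1,\ldots,h_{d-2}$. The map $h_{d-1}\mapsto\theta T_d(h)$ is additive. If two values of $h_{d-1}$ are sent to the same cube, then their difference satisfies $\|\theta T_d(h)\|\le1/P$. Moreover, the suprema of $(1+P\|\xi\|)^{-n-1}$ over the cubes have sum $O(1)$. Hence~\eqref{e:differenced} and~\eqref{e:linear} give
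$$
\mathcal E^{2^{d-2}}\ll P^{-r}\,\#\{h:|h|\ll P,\ \|\theta T_d(h)\|\le1/P\}.
$$
For $A_1,\ldots,A_d\ge1$, define
$$
\mathcal B(A_1,\ldots,A_d)\coloneqq\sum_{h_1\in\Z^{I_1}}\cdots\sum_{h_d\in\Z^{I_d}}\gamma_{A_1}(h_1)\cdots\gamma_{A_d}(h_d)\,e(\theta T(h_1,\ldots,h_d)).
$$
Applying~\eqref{e:poisson} to the sum over $h_d$ expresses $\mathcal B(P,\ldots,P)$ as a sum of positive terms. Every $h$ counted above contributes $\gg P^{-r}$ to it. Therefore
\begin{equation}\label{e:EB}
\mathcal E^{2^{d-2}}\ll\mathcal B(P,\ldots,P).
\end{equation}

\emph{Shrinking.}\par
Write $Q=\cQ(\theta)$, fix a small $\nu\in(0,1)$, and set
$$
H\coloneqq Q^{(1-\nu)/(d-1)},\qquad B\coloneqq P^dH^{1-d}=P^dQ^{\nu-1}.
$$
Since $Q\le P^{d/2}\le P^{d-1}$, we have $1\le H\le P\le B$.

We can apply Lemma~\ref{l:shrink} to any two of the variables in $\mathcal B$ while the others are fixed, and then sum over the others with their positive weights. In each of the two resulting terms, one of the two lengths has become $H$ and their product is unchanged. We start with the first two variables. At each later step we pair the variable whose length has just grown with a variable not yet used. After $d-1$ steps we have
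\begin{equation}\label{e:shrunk}
\mathcal B(P,\ldots,P)\ll\sum_{k=1}^d\mathcal B_k,
\end{equation}
where $\mathcal B_k$ has length $B$ in position $k$ and length $H$ in all other positions. By~\eqref{e:poisson},
$$
\mathcal B_k=\sum_{h=(h_j)_{j\ne k}}\gamma_H(h)\,G_B(\theta T_k(h)).
$$

\emph{Counting.}\par
A fixed affine variety of dimension $D$ has $O(t^D)$ integer points of length at most $t$, for $t\ge1$. Since $X_k$ has codimension $\rho$, summation over dyadic shells shows that the terms with $T_k(h)=0$ contribute $O(H^{-\rho})$ to $\mathcal B_k$.

Suppose that $T_k(h)\ne0$, and let $q$ be the absolute value of a nonzero coordinate of $T_k(h)$. Then $1\le q\ll|h|^{d-1}$. By the definition of the height, either $q\ge Q$ or $P^d\|q\theta\|\ge Q$. Accordingly, either
$$
|h|/H\gg Q^{\nu/(d-1)}\qquad\text{or}\qquad B\|\theta T_k(h)\|\ge Q^\nu.
$$
We use the decay of $\gamma_H$ in the first case and~\eqref{e:G} in the second. These terms then contribute $O(\exp(-c_1Q^{2\nu/(d-1)}))$ for some $c_1=c_1(F_0)>0$. Altogether
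$$
\mathcal B_k\ll_\nu Q^{-(1-\nu)\rho/(d-1)}.
$$
With $\nu$ small enough in terms of $\varepsilon$ and $n$, the proposition follows from~\eqref{e:EB} and~\eqref{e:shrunk}.
\end{proof}

\section{The mean value estimate}\label{s:mean}

We prove a version of Theorem~\ref{t:mean} over an arbitrary set of frequencies, which will later be the minor arcs. Fix $i\in[n]$, and write $x=(u,x')$, where $u=x_i$ and $x'$ consists of the other variables. Define
\begin{equation}\label{e:D}
D_i(\alpha)\coloneqq\biggl(P^{1-n}\sum_{x'\in\Z^{n-1}}\omega(x'/P)^2\,\bigl|\E_{u\in[P]}f_i(u)e(\alpha F(u,x'))\bigr|^2\biggr)^{1/2}.
\end{equation}

\begin{proposition}[Mean value over a set of frequencies]\label{p:mean}
Suppose that $F$ satisfies~\eqref{e:rank}. There exists $c=c(d)\in(0,1)$ such that, for every nonempty measurable $E\subseteq\T$ and all $f_1,\ldots,f_n\colon[P]\to\C$,
$$
\int_E|S(\alpha)|\,\mathrm d\alpha\ll P^{n-d}\Bigl(\sup_{\alpha\in E}D_i(\alpha)\Bigr)^c\|f_i\|_2^{1-c}\prod_{j\ne i}\|f_j\|_2.
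$$
\end{proposition}

\begin{proof}
By homogeneity we may assume that $\|f_j\|_2=1$ for all $j$. Put $\delta=\sup_ED_i$ and $K=(d-1)2^{d+1}+1$. Condition~\eqref{e:rank} says that $\rk(F)\ge2K+1$. By Lemma~\ref{l:split}, there is a partition $[n]=\{i\}\sqcup Y\sqcup Z$ with $\rho(Y),\rho(Z)\ge K$. We write $x=(u,y,z)$ accordingly.

\emph{The operators.}\par
Let $\mathcal H_Y$ be the space of functions on $\Z^Y\cap[-P,2P]^Y$, with inner product $P^{-|Y|}\sum_yf(y)\overline{g(y)}$. Define $\mathcal H_Z$ in the same way. Let $M_\alpha\colon\mathcal H_Z\to\mathcal H_Y$ be given by
\begin{align*}
M_\alpha g(y)&\coloneqq P^{-|Z|}\sum_zk_\alpha(y,z)g(z),\\
k_\alpha(y,z)&\coloneqq\omega(y/P)\omega(z/P)\,\E_{u\in[P]}f_i(u)e(\alpha F(u,y,z)).
\end{align*}
The functions $f_Y(y)=\prod_{j\in Y}f_j(y_j)$ and $f_Z(z)=\prod_{j\in Z}f_j(z_j)$ are unit vectors, and
\begin{equation}\label{e:coefficient}
S(\alpha)=P^n\langle M_\alpha f_Z,\overline{f_Y}\rangle.
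\end{equation}
The Hilbert--Schmidt norm of $M_\alpha$ is exactly $D_i(\alpha)$. Thus
\begin{equation}\label{e:small}
\|M_\alpha\|\le\delta\qquad(\alpha\in E).
\end{equation}

\emph{Almost orthogonality.}\par
The operator $M_\alpha^*M_\beta$ has kernel
\begin{align*}
\mathcal K(z',z)={}&\omega(z/P)\omega(z'/P)\,\E_{u,u'\in[P]}f_i(u)\overline{f_i(u')}\\
&\times P^{-|Y|}\sum_y\omega(y/P)^2e\bigl(\beta F(u,y,z)-\alpha F(u',y,z')\bigr),
\end{align*}
and $\|M_\alpha^*M_\beta\|^2\le P^{-2|Z|}\sum_{z,z'}|\mathcal K(z',z)|^2$. We apply Cauchy--Schwarz in $(u,u')$ to remove $f_i$. We then write
$$
(u',y,z')=(u,y,z)+s,\qquad s\in\Z^{Y^c}.
$$
Only $O(P^{|Y^c|})$ values of $s$ occur. Since the summands are nonnegative, we may now bound $\omega(z'/P)$ by $1$, drop the condition on $u'$, and majorize the condition $u\in[P]$ by $\omega(u/P)^2$. With $w(u,y,z)\coloneqq\omega(u)\omega(y)^2\omega(z)$, this gives
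$$
\|M_\alpha^*M_\beta\|^2\ll\sup_{s\in\Z^{Y^c}}P^{-|Y^c|}\sum_{x_{Y^c}}\Bigl|P^{-|Y|}\sum_{x_Y}w(x/P)e\bigl(\beta F(x)-\alpha F(x+s)\bigr)\Bigr|^2.
$$

For each fixed $s$, the polynomial $\beta F(x)-\alpha F(x+s)$ differs from $(\beta-\alpha)F_0(x)$ by terms of degree less than $d$. We may therefore apply Proposition~\ref{p:weyl} with $I_1=Y$, with $I_2=\cdots=I_d=[n]$, and with all $b_j$ equal to $1$. The exponent there is
$$
\frac{\rho(Y)}{(d-1)2^{d-2}}\ge8+\frac1{(d-1)2^{d-2}}.
$$
Taking $\varepsilon=1/((d-1)2^{d-1})$, we obtain
\begin{equation}\label{e:orthogonal}
\|M_\alpha^*M_\beta\|^{1/2}\ll\cQ(\alpha-\beta)^{-\kappa},\qquad\kappa\coloneqq2+\frac1{(d-1)2^{d+1}}.
\end{equation}
Exchanging the roles of $Y$ and $Z$ gives the same bound for $\|M_\alpha M_\beta^*\|^{1/2}$.

\emph{Summing the operators.}\par
Choose $c=c(d)\in(0,1)$ with $\kappa(1-c)>2$. Taking a weighted geometric mean of the bounds from~\eqref{e:small} and~\eqref{e:orthogonal}, we find for $\alpha,\beta\in E$ that
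$$
\max\{\|M_\alpha^*M_\beta\|,\|M_\alpha M_\beta^*\|\}^{1/2}\ll\delta^c\,\cQ(\alpha-\beta)^{-\kappa(1-c)}.
$$
Choose a measurable function $\zeta$ of modulus $1$ with $\zeta(\alpha)S(\alpha)=|S(\alpha)|$. We apply Lemma~\ref{l:cotlar} to the operators $\zeta(\alpha)M_\alpha$ and then use~\eqref{e:height} with $Q=1$. Together with~\eqref{e:coefficient}, this yields
$$
\int_E|S(\alpha)|\,\mathrm d\alpha\le P^n\Bigl\|\int_E\zeta(\alpha)M_\alpha\,\mathrm d\alpha\Bigr\|\ll P^n\delta^c\int_\T\cQ(\theta)^{-\kappa(1-c)}\,\mathrm d\theta\ll\delta^cP^{n-d},
$$
which is the desired bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mean}]
For fixed $\alpha$ and $x'$, the phase in~\eqref{e:D} is a polynomial of degree at most $d$ in $u$. Hence $D_i(\alpha)\ll\|f_i\|_{u^{d+1}}$ for every $\alpha$. Now take $E=\T$ in Proposition~\ref{p:mean}.
\end{proof}

\section{Prime solutions}\label{s:primes}

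From now on, $f_j$ is the restriction of $\vartheta$ to the interval $(a_jP,b_jP]$, and $S(\alpha)$ is the corresponding sum~\eqref{e:S}. Thus $0\le f_j\le L$, and
\begin{equation}\label{e:circle}
R_F(m;P)=\int_\T S(\alpha)e(-\alpha m)\,\mathrm d\alpha.
\end{equation}
We may assume that $P$ is large. The treatment of the local factors and of the major arcs is standard, and it needs only Birch's condition~\eqref{e:birch}.

\subsection{The local factors}

For $(a,q)=1$ and $\tau\in\R$, define
$$
C(a,q)\coloneqq\phi(q)^{-n}\sum_{b\in((\Z/q\Z)^\times)^n}e\Bigl(\frac{aF(b)}q\Bigr),\qquad v(\tau)\coloneqq\int_{\mathcal R}e(\tau F_0(t))\,\mathrm dt.
$$

\begin{lemma}[Singular series and singular integral]\label{l:local}
Suppose that $F$ satisfies~\eqref{e:birch}. There exists $\eta\in(0,1]$ for which the following hold.
\begin{enumerate}
\item We have $C(a,q)\ll q^{-2-\eta}$ and $v(\tau)\ll(1+|\tau|)^{-2-\eta}$.
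\item We have
$$
\mathfrak S(m)=\sum_{q\ge1}\sum_{\substack{a\bmod q\\(a,q)=1}}C(a,q)e\Bigl(-\frac{am}q\Bigr),\qquad\mathfrak J(\mu)=\int_\R v(\tau)e(-\tau\mu)\,\mathrm d\tau.
$$
Each $\sigma_p$ is continuous on $\Z_p$, and $\sigma_p(m)=1+O(p^{-1-\eta})$ uniformly in $m$.
\item If $F(x)=m$ has a nonsingular solution in $(\Z_p^\times)^n$, then $\sigma_p(m)>0$. If $F_0(t)=\mu$ has a nonsingular solution in the interior of $\mathcal R$, then $\mathfrak J(\mu)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p:weyl} with every $I_j$ equal to $[n]$, and use the first assertion of Lemma~\ref{l:split}. This gives $\eta\in(0,1]$ such that
\begin{equation}\label{e:unweighted}
P^{-n}\sum_x\omega(x/P)e(\Phi(x))\ll\cQ(\theta)^{-2-2\eta}
\end{equation}
whenever $\Phi-\theta F_0$ has degree less than $d$.

Take $\Phi(x)=(aF(x)+k\cdot x)/q$ with $k\in\Z^n$, and let $P\to\infty$. Since $\cQ(a/q)=q$ for large $P$, we obtain
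$$
q^{-n}\sum_{b\bmod q}e\Bigl(\frac{aF(b)+k\cdot b}q\Bigr)\ll q^{-2-2\eta}.
$$
The indicator function of the integers $b$ coprime to $q$ equals
$$
\sum_{l\mid q}\frac{\mu(l)}l\sum_{k\bmod l}e(kb/l),
$$
where $\mu(l)$ is the M\"obius function. The absolute values of these coefficients have sum at most the number of divisors of $q$. We use this expansion in each variable. The divisor bound and the estimate $q/\phi(q)\ll_\varepsilon q^\varepsilon$ then give $C(a,q)\ll q^{-2-\eta}$.

Next let $|\tau|\ge2$ and $\xi\in\R^n$. Take $\Phi(x)=\tau P^{-d}F_0(x)+\xi\cdot x/P$ in~\eqref{e:unweighted}. For large $P$ we have $\cQ(\tau P^{-d})=|\tau|$, so in the limit
$$
\int_{\R^n}\omega(t)e(\tau F_0(t)+\xi\cdot t)\,\mathrm dt\ll|\tau|^{-2-2\eta},
$$
uniformly in $\xi$. Convolve the indicator function of $\mathcal R$ with the normalized indicator function of a cube of side $|\tau|^{-3}$ centred at the origin. This changes it by $O(|\tau|^{-3})$ in $L^1$, and the Fourier transform of the result has $L^1$ norm $O((\log|\tau|)^n)$. Since $\omega=1$ on $\mathcal R$, Fourier inversion gives the bound for $v(\tau)$. This proves~(1).

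The series and the integral in~(2) converge absolutely by~(1). The sum over $a$ is multiplicative in $q$, by the Chinese remainder theorem. By orthogonality, the terms with $q\mid p^k$ add up to the $k$th term of the sequence defining $\sigma_p(m)$. The convergence is uniform for $m\in\Z_p$, which gives the assertions about $\sigma_p$ and $\mathfrak S$. The formula for $\mathfrak J$ is Fourier inversion for the image measure, whose Fourier transform $v$ is integrable.

For~(3), Hensel's lemma gives $\gg p^{k(n-1)}$ solutions in units modulo $p^k$, with a constant independent of $k$. In the real case, the implicit function theorem shows that the image measure dominates a positive multiple of Lebesgue measure near $\mu$.
\end{proof}

\subsection{The major arcs}

Let $B\ge1$ and $Q=L^B$. The major arcs are
$$
\mathfrak M\coloneqq\bigcup_{q\le Q}\ \bigcup_{\substack{a\bmod q\\(a,q)=1}}\{a/q+\beta:|\beta|\le QP^{-d}\},
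$$
and $\mathfrak m\coloneqq\T\setminus\mathfrak M$. For large $P$ the arcs are disjoint, and their total measure is $O(Q^3P^{-d})$. Every $\alpha\in\mathfrak m$ satisfies $\cQ(\alpha)>Q$.

\begin{proposition}[Major arc contribution]\label{p:major}
Suppose that $F$ satisfies~\eqref{e:birch}. Then, uniformly in $m\in\Z$,
$$
\int_{\mathfrak M}S(\alpha)e(-\alpha m)\,\mathrm d\alpha=P^{n-d}\bigl(\mathfrak S(m)\mathfrak J(m/P^d)+O_B(Q^{-\eta})\bigr).
$$
\end{proposition}

\begin{proof}
Let $q\le Q$ and $(b,q)=1$, and let $J\subseteq[0,P]$ be an interval of length $|J|$. The Siegel--Walfisz theorem gives $c_B>0$ such that
\begin{equation}\label{e:SW}
\sum_{\substack{x\in J\\x\equiv b\bmod q}}\vartheta(x)=\frac{|J|}{\phi(q)}+O_B\bigl(P\exp(-c_B\sqrt L)\bigr).
\end{equation}
Let $\alpha=a/q+\beta$ lie on a major arc, and divide $\mathcal R$ into $\lceil Q^6\rceil^n$ congruent boxes by subdividing each side equally. If $x/P$ and $t$ lie in the same box, then
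$$
\beta F(x)=P^d\beta F_0(t)+O(Q^{-5}).
$$
We split the sum over each box into residue classes modulo $q$ and apply~\eqref{e:SW} in each variable. The number of boxes and classes is $L^{O_B(1)}$, and the tuples that contain a prime divisor of $q$ contribute $O(P^{n-1}L)$ in total. Hence
$$
S(a/q+\beta)=P^n\bigl(C(a,q)v(P^d\beta)+O_B(Q^{-5})\bigr).
$$
Integrating over $\mathfrak M$ and dividing by $P^{n-d}$, we get
$$
\sum_{q\le Q}\sum_{\substack{a\bmod q\\(a,q)=1}}C(a,q)e\Bigl(-\frac{am}q\Bigr)\int_{-Q}^Qv(\tau)e\Bigl(-\frac{\tau m}{P^d}\Bigr)\,\mathrm d\tau+O_B(Q^{-2}).
$$
By Lemma~\ref{l:local}, completing the sum and the integral changes this by $O(Q^{-\eta})$.
\end{proof}

\subsection{Proofs of the theorems}

Suppose that $F$ satisfies~\eqref{e:birch}. By~\eqref{e:circle} and Proposition~\ref{p:major}, formula~\eqref{e:HL} follows once we show that
\begin{equation}\label{e:minor}
\int_{\mathfrak m}|S(\alpha)|\,\mathrm d\alpha\ll_{A,B}P^{n-d}L^{-A}
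\end{equation}
whenever $B$ is large enough in terms of $A$ and $F$.

\subsubsection{Arbitrary polynomials}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Since $\|f_j\|_2\le L$ for every $j$, Proposition~\ref{p:mean} gives
$$
\int_{\mathfrak m}|S(\alpha)|\,\mathrm d\alpha\ll P^{n-d}L^n\Bigl(\sup_{\alpha\in\mathfrak m}D_i(\alpha)\Bigr)^c
$$
for each $i$. Put $A'=(A+n)/c$. To prove~\eqref{e:minor}, it suffices to find one index $i$ for which
\begin{equation}\label{e:gain}
D_i(\alpha)\ll_{A,B}L^{-A'}\qquad(\alpha\in\mathfrak m)
\end{equation}
when $B$ is large.

Suppose first that $F_0$ is not diagonal. Choose $i\ne j$ such that $\partial_i\partial_jF_0$ is not identically zero. We apply Proposition~\ref{p:weyl} with
$$
I_1=\{i\},\qquad I_2=[n]\setminus\{i\},\qquad I_l=[n]\quad(3\le l\le d).
$$
The restricted multilinear form is nonzero, so $\rho\ge1$. Take $w=\omega$, $\Phi=\alpha F$, $b_2(x)=f_i(x_i)/L$, and $b_l=1$ for $l\ge3$. Then $\mathcal E=L^{-2}D_i(\alpha)^2$, and hence
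$$
D_i(\alpha)\ll L\,\cQ(\alpha)^{-1/((d-1)2^d)}.
$$
Since $\cQ(\alpha)>L^B$ on $\mathfrak m$, this proves~\eqref{e:gain}.

Suppose now that $F_0$ is diagonal. Choose $i$ such that the coefficient $a$ of $x_i^d$ is nonzero. For every fixed $x'$, the polynomial $u\mapsto\alpha F(u,x')$ has leading coefficient $a\alpha$, and
$$
\cQ(a\alpha)\ge\cQ(\alpha)/|a|>L^{B-1}
$$
for $\alpha\in\mathfrak m$ and large $P$. If $B$ is large, Lemma~\ref{l:hua} shows that the inner average in~\eqref{e:D} is $O_A(L^{-A'})$, uniformly in $x'$. Thus~\eqref{e:gain} holds in this case too.
\end{proof}

\subsubsection{Generic polynomials}

\begin{proof}[Proof of Theorem~\ref{t:generic}]
Fix a partition $[n]=J_1\sqcup\cdots\sqcup J_d$ with $|J_j|\le\lceil n/d\rceil$, and put $I_j=[n]\setminus J_j$. Since $n\ge d2^d+2$ and $d\ge2$, we have
$$
|I_j|\ge\Bigl\lfloor\frac{(d-1)n}d\Bigr\rfloor\ge(d-1)2^d+1.
$$
Let $U$ be the set of nonsingular forms in the open set supplied by Lemma~\ref{l:generic}. It is open and nonempty. If $F_0\in U$, then $F$ satisfies~\eqref{e:birch} and $\rho(I_1,\ldots,I_d)>(d-1)2^d$.

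For $1\le j\le d$, put $b_j(x)=\prod_{i\in J_j}(f_i(x_i)/L)$. This function is bounded by $1$ and is independent of the coordinates in $I_j$. We remove $b_1$ from $S(\alpha)$ by applying Cauchy--Schwarz in the variables indexed by $J_1$. Proposition~\ref{p:weyl}, with $w=\omega$ and $\Phi=\alpha F$, then gives
$$
S(\alpha)\ll P^nL^n\mathcal E^{1/2}\ll P^nL^n\,\cQ(\alpha)^{-s}
$$
for some $s=s(d)>2$. By~\eqref{e:height}, the integral of $|S|$ over $\mathfrak m$ is $O(P^{n-d}L^{n-(s-2)B})$. This proves~\eqref{e:minor} for large $B$.
\end{proof}

\subsubsection{Nonsingular forms}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Here $F=F_0$ and $\rk(F)=n$, so Theorem~\ref{t:main} applies. The gradient of $F$ is nonzero at every nonzero real or $p$-adic point.

We first bound the singular series from below. By Lemma~\ref{l:local}, there is $p_0$ such that $\prod_{p>p_0}\sigma_p(m)\ge1/2$ for all $m$. For $p\le p_0$, the function $\sigma_p$ is continuous and positive on the compact set $F((\Z_p^\times)^n)$. Hence $\mathfrak S(m)\gg1$, uniformly over the integers $m$ that lie in all of these sets.

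For~(2), homogeneity gives $t\in(0,1)^n$ with $\mu\coloneqq F(t)>0$. Take $\mathcal R=(0,1]^n$ and $P=\lceil(m/\mu)^{1/d}\rceil$. As $m\to\infty$ we have $\mathfrak J(m/P^d)\to\mathfrak J(\mu)>0$. Formula~\eqref{e:HL} therefore gives $R_F(m;P)>0$ for all large $m$ satisfying the local conditions.

For~(1), let $t\in(0,1)^n$ be any zero of $F$; such zeros exist by homogeneity. If $\mathcal R$ contains $t$ in its interior, then $\mathfrak J(0)>0$, and~\eqref{e:HL} gives a prime zero in $P\mathcal R$ for all large $P$. Letting the box shrink to $t$, we find scales $P_k\to\infty$ and prime zeros $x^{(k)}$ with $x^{(k)}/P_k\to t$.

Suppose that a nonzero polynomial $G$ vanishes at every prime zero of $F$. Its leading form $G_0$ then vanishes at every such $t$. These points form a real manifold of dimension $n-1$, and $F$ is irreducible over $\C$, being nonsingular in at least three variables. Hence $F$ divides $G_0$. The polynomial $G-G_0$ also vanishes at every prime zero and has smaller degree. By induction $F$ divides $G$, which proves Zariski density.
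\end{proof}

\end{document}
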